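# INTERACTING BROWNIAN PARTICLES AT FIXED TEMPERATURE. SHAPE AND MOTION OF A LIQUID DROPLET

Claude

*Autonomous unpublished manuscript*

We study Brownian particles on a torus of side $L$ in dimension $d\ge2$, interacting through the Widom–Rowlinson Hamiltonian. The temperature is low but independent of $L$, and the density lies between those of the vapor and the liquid. We prove that the particles separate into the two phases and that the liquid fills an isoperimetric region, which is a ball when its volume is small. We then prove that, in equilibrium and on the time scale $L^{d+2}$, this droplet performs a Brownian motion. Its inverse diffusion coefficient is the total mass minus the effective conductivity of the two-phase density profile.

**1. Introduction.** Let $d\ge2$, let $L$ be a large integer, and write $\mathbb T_L=(\mathbb R/L\mathbb Z)^d$ and $\mathbb T=\mathbb T_1$. We consider $N$ particles in $\mathbb T_L$ driven by independent standard Brownian motions $w_i$:

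$$dx_i(t)=-\frac\beta2\nabla_{x_i}H(\mathbf x(t))\,dt+dw_i(t),\qquad 1\le i\le N. \tag{1.1}$$

The energy is the volume covered by the unit balls around the particles,

$$H(\mathbf x)=\Big|\bigcup_{i=1}^N B(x_i,1)\Big|. \tag{1.2}$$

This is the fluid of Widom and Rowlinson [21]. The interaction has finite range and is invariant under Euclidean motions. Since the drift is bounded, (1.1) has a unique solution in law. It is reversible under the canonical Gibbs measure $\mu_N\propto e^{-\beta H}d\mathbf x$, which we take as the initial law.

For large $\beta$ the model has a vapor phase and a liquid phase, with densities $0<\rho_-<\rho_+$ [19]. We *fix* $\beta\ge\beta_0(d)$ and let $L\to\infty$ with

$$N/L^d\longrightarrow\bar\rho=\rho_-+v(\rho_+-\rho_-),\qquad 0<v<1. \tag{1.3}$$

The macroscopic state of the system is the measure on $\mathbb T$ given by

$$\pi^L_t=\pi(\mathbf x(L^{d+2}t)),\qquad \pi(\mathbf x)=L^{-d}\sum_i\delta_{x_i/L}.$$

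There are two results. The first says that $\pi$ is close to a profile $\rho_E=\rho_-+(\rho_+-\rho_-)1_E$, where $E\subset\mathbb T$ has least perimeter among the sets of volume $v$; see Theorem 3.1. For small $v$, the set $E$ is a ball $B$. The second says that $\pi^L_t$ then converges in law, as a process, to $\rho_B(y-\eta(t))\,dy$, where

$$\eta(t)-\eta(0)=\frac{w(t)}{\sqrt m},\qquad m=\bar\rho-\min_{\psi\in H^1(\mathbb T)}\int_{\mathbb T}\rho_B\,|e_1-\nabla\psi|^2dy, \tag{1.4}$$

and $w$ is a standard Brownian motion; see Corollary 4.2. Theorem 4.1 covers other minimizers as well, such as slabs, cylinders and bubbles.

The center of mass of the particles is a Brownian motion with limiting variance $t/\bar\rho$. By (1.4) the droplet is strictly faster. It can also advance by evaporating on one side and condensing on the other, and the minimum in (1.4) accounts exactly for this effect.

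Section 2 collects the properties of the two phases. The main theorems are stated and proved in Sections 3 and 4. One estimate used in Section 4, which is the core of the dynamic argument, is proved in Section 5. Section 6 contains some remarks.

The problem comes from Funaki [9], who studied (1.1) with a pair potential as a model for the motion of a Wulff shape. Letting $\beta$ grow like a power of $L$, he showed that a crystal moves as a rigid body on the time scale $L^{d+2}$, with translation $w(t)/\sqrt{\bar\rho}$. He named the case of small fixed temperature as the natural open problem, and pointed out that it requires an understanding of the phase transition. We solve this problem for (1.2), the standard continuum Hamiltonian with a proved liquid–vapor transition. It is not a pair potential, and its dense phase is a liquid, so there is no rotation to observe. The crystalline case is not treated here.

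The closest later dynamic result that we know is due to Gois and Landim [11]. They obtain Brownian motion for a square droplet of the planar lattice gas, again as the temperature vanishes. Fixed temperature was studied, mainly numerically, in [8]. On the static side, the Wulff construction is known for the Ising model [7, 3, 4]. For (1.2) in the plane, den Hollander, Jansen, Kotecký and Pulvirenti [12] analyze droplets in a fixed volume as $\beta\to\infty$. We know of no earlier shape theorem for this model at fixed temperature.

Several of our tools are borrowed. The cluster representation is that of [5, 10], and the exchange of parts of two configurations goes back to van den Berg [2]. Section 3 follows the $L^1$ scheme of [3, 4]. Section 4 uses a resolvent argument in the spirit of [15] and the decomposition of [16]. Lemma 5.1 is a form of the Boltzmann–Gibbs principle (see [20] for Brownian particles on the diffusive scale), and its proof uses canonical paths [14]. It needs no spectral gap. Instead, two distant patches of one configuration are exchanged particle by particle, and a geometric inequality bounds the energy barrier of this operation by the Peierls cost of the patches.

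**2. The two phases.** We write $S^r$ for the closed $r$-neighborhood of a set $S$, and $\theta_z$ for the shift by $-z$. Configurations are regarded as sets, so that $H(\omega)=|\omega^1|$.

*Cells* are the closed cubes of the grid $a\mathbb Z^d$, where $1/a$ is an integer and $\bar a:=a\sqrt d\le1/20$. The number $a$ depends only on $d$ and is fixed in Section 5.3. After that, $\beta_0(d)$ is taken large. Constants $C_d$ depend only on $d$, constants $C_a$ only on $d$ and $a$, while $c$ and $C$ may also depend on $\beta$. All may change from line to line.

2.1. *Colors and clusters.* Let $\mathbb P_L$ be the law of two independent Poisson processes $\omega_+,\omega_-$ of intensity $\beta$ on $\mathbb T_L$, conditioned on $\operatorname{dist}(\omega_+,\omega_-)>1$. Put $\omega=\omega_+$ and $\xi=\omega_+\cup\omega_-$. Join two points of $\xi$ by an edge if their distance is at most 1. The components of this graph are called *clusters*, and $k(\xi)$ is their number. The definition gives three standard facts.

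(a) Given $\omega_\mp$, the set $\omega_\pm$ is Poisson of intensity $\beta$ outside $\omega_\mp^1$. In particular it is dominated by a Poisson process.

(b) The set $\omega$ has density proportional to $e^{-\beta H}$ with respect to the Poisson law. Given $\#\omega=N$, its law is $\mu_N$.

(c) The set $\xi$ has density proportional to $2^{k(\xi)}$. Given $\xi$, the clusters are colored by independent fair coins.

To make the coloring local, we mark each point with an independent fair coin and a uniform label. A finite cluster takes the coin of its point with the least label.

A *boundary condition* for a bounded set $\Lambda\subset\mathbb R^d$ is a finite set $\zeta\subset\Lambda^c$, possibly with extra edges between its points. Let $\nu_\Lambda^\zeta$ be the law of the marked configuration in $\Lambda$ with density proportional to $2^{k(\xi\cup\zeta)}$. Under $\mathbb P_L$, the conditional law in a region of diameter at most $L/2$, given the marked points outside it, has this form.

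LEMMA 2.1. *Let $S$ be a union of $n$ nonoverlapping cubes of side $a$. Under $\mathbb P_L$, and under every $\nu^\zeta_\Lambda$ with $\Lambda\supset S$,*

$$e^{-Cn}\le P(\xi\cap S=\emptyset\mid\xi\setminus S)\le p^n,\qquad p:=C_de^{-\beta a^d}.$$

PROOF. The points in one cube are mutually adjacent, and at most $C_d$ clusters come within distance 1 of it. Hence adding any points in $S$ changes $k$ by an amount $\Delta k\in[-C_dn,n]$. The conditional probability equals $e^{-\beta|S|}/E[2^{\Delta k}]$, where the expectation is over a Poisson process in $S$. $\square$

2.2. *Hulls and mixing.* The outer boundary of a compact connected set is the boundary of the unbounded component of its complement. It is connected, because $\mathbb R^d$ is unicoherent.

Let $\mathcal B$ be a family of cells. A cell of $\mathcal B$ is *chained* to a set $Q$ if it can be reached from $Q$ through cells of $\mathcal B$ with successive distances at most 8. Let $Q$ be compact and convex, and suppose that the family $\mathcal C$ of cells chained to $Q$ is finite. Take the union of the cells meeting the connected set $(Q\cup\mathcal C)^4$, and fill in the bounded components of its complement. We call the result $D$ the *hull* of $Q$. The cells meeting $(\partial D)^2$ form its *collar*.

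The collar is connected. Each of its cells contains a point whose distance from $Q\cup\mathcal C$ lies in $[2,7]$. Therefore *no cell of the collar belongs to $\mathcal B$*. Set

$$\operatorname{err}(Q,r)=C(r+\operatorname{diam}Q)^de^{-r},\qquad r\ge2.$$

LEMMA 2.2. *Let $Q$ be compact and convex, let $\Lambda,\Lambda'\supset Q^r$, and let the event $\mathcal A$ depend on the marked configuration in $Q$. For all boundary conditions and all integers $m\ge1$,*

$$\nu_\Lambda^\zeta(\mathcal A)\le C_d^{\,m-1}\,\nu_{\Lambda'}^{\zeta'}(\mathcal A)+\operatorname{err}(Q,r)^m.$$

PROOF. We may assume $r\ge20$. Take independent samples $\xi,\xi'$ of the two measures, and call a cell in $Q^r$ bad if it is empty in at least one of them. Any $n$ given cells are bad with probability at most $(2p)^n$. A chain of bad cells that starts from $Q$ and leaves $Q^{r-8}$ has at least $r/9-1$ cells. Counting chains shows that, for large $\beta$, there are $m$ disjoint ones with probability at most $\operatorname{err}(Q,r)^m$.

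Otherwise, by Menger's theorem, some set of at most $m-1$ bad cells meets all such chains. Choose it by a fixed rule, and let $D$ be the hull of $Q$ with respect to the other bad cells. Then $D$ and its collar lie in $Q^r$, and the collar has at most $m-1$ bad cells.

Now exchange $\xi\cap D$ and $\xi'\cap D$. The bad cells do not change, so this is an involution preserving the product of the Poisson laws. It preserves the total number of clusters, in the two samples together, having no point in $(\partial D)^1$. In each sample the number of remaining clusters is at most $1+3^d(m-1)$, since points in touching cells are adjacent. It equals 1 if $m=1$. The product density thus changes by a factor at most $C_d^{\,m-1}$, and $\{\xi\in\mathcal A\}$ is mapped into $\{\xi'\in\mathcal A\}$. $\square$

For a finite cluster $Z$ without extra edges, let $\gamma(Z)$ be the outer boundary of $Z^{1/2}$. Its points are at distance exactly $1/2$ from $Z$, so

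$$\text{the open ball of radius }1/2\text{ around any }y\in\gamma(Z)\text{ contains no point of }\xi. \tag{2.1}$$

Given $Q$ and $r$, call a cluster of $\xi\cap Q^{r+1}$ *long* if it meets $Q$ and is not contained in $Q^r$. Let $\sigma_\pm$ be the coloring of $\xi\cap Q$ in which long clusters get the color $\pm$ and the others use their coins. If there is at most one long cluster, the true coloring in $Q$ is $\sigma_+$ or $\sigma_-$.

LEMMA 2.3. *The two-color model in $\mathbb R^d$ has translation invariant Gibbs measures $\mathbb P_\pm$, with a common uncolored marginal $\nu$, such that the following hold for compact convex sets $Q,Q_i$. Distances between laws are in total variation.*

(i) *Let $\Lambda\supset Q^{3r}$. Under $\nu^\zeta_\Lambda$, there is more than one long cluster with probability at most $\operatorname{err}(Q,r)$, and the law of $\sigma_\pm$ is within $\operatorname{err}(Q,r)$ of the restriction of $\mathbb P_\pm$ to $Q$.*

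(ii) *If the $Q_i$ have mutual distances at least $5r$, the joint law in these sets under $\mathbb P_\pm$ is within $\sum_i\operatorname{err}(Q_i,r)$ of the product of its marginals.*

(iii) *Under $\mathbb P_\pm$, a cluster of color $\mp$ and diameter at least $r$ meets $Q$ with probability at most $\operatorname{err}(Q,r)$.*

(iv) *The intensities $\rho_\pm$ of $\omega$ under $\mathbb P_\pm$ satisfy $0<\rho_-<\rho_+$, and $\rho_-/\rho_+\to0$ as $\beta\to\infty$.*

PROOF. Let $\Lambda$ be a large cube made of cells, let $\zeta$ have a point in each outside cell touching $\Lambda$, and give the cluster of $\zeta$ the color $\pm$. This is the two-color model in $\Lambda$ with boundary condition $\pm$. For any other cluster $Z$, the cells meeting $\gamma(Z)$ lie in $\Lambda$ and are empty by (2.1). They form a connected family of at least $\operatorname{diam}Z$ cells surrounding $Z$. Lemma 2.1 and a Peierls sum give the bound in (iii) for all such clusters.

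Hence the coloring in $Q$ is $\sigma_\pm$ up to probability $\operatorname{err}(Q,r)$. Apply Lemma 2.2 with $m=1$ to $Q^{r+1}$. It shows that these measures converge locally in total variation as $\Lambda\uparrow\mathbb R^d$, and that the limits satisfy the second assertion of (i). The limits are Gibbs measures satisfying (iii). Translation invariance follows from that assertion, and so does (ii), by successive conditioning.

For the first assertion of (i), take the hull of $Q$ with respect to the empty cells. Up to probability $\operatorname{err}(Q,r)$ it lies in $Q^r$ together with its collar, and then every long cluster contains all points of the collar.

Finally, (a) gives $\rho_\pm=\beta\,\mathbb P_\pm(\omega_-\cap B(0,1)=\emptyset)>0$. By Lemma 2.1 and the Peierls sum, $\rho_+/\beta\to1$ and $\rho_-/\beta\to0$. $\square$

Lemma 2.2 and the bound $P(\xi\cap S=\emptyset)\le p^n$ pass to the limit $\nu$. Under $\mathbb P_\pm$, the set $\omega$ is a Gibbs process for $\beta H$ with activity $\beta$. By (ii) and (a),

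$$\operatorname{Var}_\pm\#(\omega\cap Q)\le C|Q^1|. \tag{2.2}$$

2.3. *Mesoscopic boxes.* From now on,

$$\ell=\lfloor L^{1/(2d)}\rfloor,\qquad\Lambda_\ell=(-5\ell,5\ell)^d.$$

A sequence of events is *negligible* if $L^{1-d}\log\mathbb P_L(\cdot)\to-\infty$.

LEMMA 2.4. *Let $\mathcal A_L$ depend on the colored configuration in $Q=[-6\ell,6\ell]^d$, and suppose that $\mathbb P_\pm(\mathcal A_L)\to0$ for both signs. Let $X$ be the volume fraction of $x\in\mathbb T_L$ such that the configuration seen from $x$ is in $\mathcal A_L$. Then $\{X>\delta\}$ is negligible for every $\delta>0$.*

PROOF. Take $r=\ell$. Replace $\mathcal A_L$ by the larger event that there is more than one long cluster, or $\sigma_+\in\mathcal A_L$, or $\sigma_-\in\mathcal A_L$. This event depends on the marked points in $Q^{r+1}$. Its probability under every $\nu^\zeta_{Q^{3r}}$ is at most some $q_L\to0$.

Choose $n\ge c(L/\ell)^d\ge cL^{d-1/2}$ disjoint translates of $Q^{3r}$. By successive conditioning, the number $Y$ of those in which the event occurs satisfies $\mathbb E_Le^Y\le(1+2q_L)^n$. Averaging over shifts and using Jensen's inequality gives $\mathbb E_Le^{nX}\le(1+2q_L)^n$. $\square$

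**3. Macroscopic shape theorem.** Let $I(v)>0$ be the least perimeter of a subset of $\mathbb T$ of volume $v$, and put

$$\mathcal M=\{\rho_E:\ |E|=v,\ \operatorname{Per}(E)=I(v)\}.$$

We use the standard theory of sets of finite perimeter [1]. Define the local density

$$\varrho(y)=\#(\omega\cap(Ly+\Lambda_\ell))/|\Lambda_\ell|,\qquad y\in\mathbb T.$$

The integrals of a smooth function against $\varrho\,dy$ and against $\pi$ differ by $O(\ell/L)$.

THEOREM 3.1. *Let $d\ge2$ and $\beta\ge\beta_0(d)$, and assume* (1.3). *Then*

$$\inf_{\rho\in\mathcal M}\|\varrho-\rho\|_{L^1(\mathbb T)}\longrightarrow0\qquad\text{in }\mu_N\text{-probability}.$$

*Moreover, $-L^{1-d}\log\mathbb P_L(\#\omega=N)\to\tau I(v)$ for a constant $\tau=\tau(\beta,d)\in(0,\infty)$.*

3.1. *The liquid region.*

LEMMA 3.2. *Under $\mathbb P_L$ there is a random set $E_L\subset\mathbb T$, with $LE_L$ a union of cells, such that:*

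(i) *a cluster of diameter greater than $\log L$ lies in $LE_L$ if its color is $+$, and outside $LE_L$ otherwise;*

(ii) $\mathbb E_L\exp\{L^{d-1}\operatorname{Per}(E_L)\}\le2$ *for large $L$;*

(iii) *the event $\{\operatorname{Per}(E_L)\le K,\ \|\varrho-\rho_{E_L}\|_1>\delta\}$ is negligible for all $K,\delta>0$.*

PROOF. Let $U$ be the union of the cells meeting $\omega^{1/2}$, and call the components of $\partial U$ contours. A contour $\gamma$ with fewer than $\log L$ faces is a cycle modulo 2, so it bounds a union of cells $V_\gamma$ of diameter less than $\log L$. Let $LE_L$ be the symmetric difference of $U$ and all these $V_\gamma$. Its boundary consists of the remaining contours.

The edges of a $+$ cluster, drawn as segments, lie in the interior of $U$. Those of a $-$ cluster stay at distance at least $\sqrt3/2$ from $\omega$, and hence outside $U$. A cluster of diameter greater than $\log L$ therefore avoids every $V_\gamma$. This proves (i).

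The cells touching $\partial U$ are empty, since their points have distance in $(0,1]$ from $\omega$. So $n$ given faces lie in $\partial U$ with probability at most $p^{n/2d}$. Summing over families of contours bounds the expectation in (ii) by

$$\exp\Big\{C_aL^d\sum_{n\ge\log L}(C_d\,p^{1/2d})^n\Big\}\le2.$$

For (iii), call $x$ regular if, for one of the signs, $|\varrho(x/L)-\rho_\pm|\le\delta/2$ and $x+\Lambda_\ell$ contains a path of color $\pm$ with diameter greater than $\log L$. Under $\mathbb P_\pm$ the origin is regular with probability tending to 1. Indeed, (2.2) controls the density, the collar of the hull of $[-\ell,\ell]^d$ with respect to the empty cells supplies the path, and Lemma 2.3(iii) identifies its color.

If $x$ is regular and $x+\Lambda_\ell$ misses $L\partial E_L$, then $|\varrho-\rho_{E_L}|(x/L)\le\delta/2$ by (i). When $\operatorname{Per}(E_L)\le K$, the $x$ whose boxes meet $L\partial E_L$ have volume at most $CKL^{d-1}\ell^d=o(L^d)$. By Lemma 2.4, the exceptional $x$ thus have arbitrarily small volume fraction $X$, outside a negligible event.

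Let $n_z$ be the numbers of points of $\omega$ in the unit cubes. For any $t$, the exceptional $x$ contribute at most $2tX+2L^{-d}\sum_zn_z1_{\{n_z>t\}}$ to $\int\varrho$. For large $t$, the last term is small up to probability $e^{-cL^d}$, by (a) and Cramér's bound. $\square$

3.2. *Surface tension.* For $0<h<1/10$, let

$$R=R_{n,h}=[-n/2,n/2]^{d-1}\times[-hn,hn],\qquad\hat R=R^{hn}.$$

Let $\mathcal J(R)$ be the decreasing event that no path in $\xi\cap R$ joins the 1-neighborhood of the bottom face to that of the top face. Emptying a horizontal layer shows that its probability is at least $e^{-Cn^{d-1}}$ under any boundary condition. Define

$$\tau_h=\liminf_{n\to\infty}\,-n^{1-d}\log\nu(\mathcal J(R_{n,h})),\qquad\tau=\lim_{h\downarrow0}\tau_h<\infty.$$

The limit exists since $\tau_h$ increases as $h$ decreases. Lemma 2.2 with $r=hn$ and $m=\lceil n^{d-3/2}\rceil$ gives, uniformly in $\zeta$,

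$$\log\nu^\zeta_{\hat R}(\mathcal J(R))=\log\nu(\mathcal J(R_{n,h}))+o(n^{d-1}). \tag{3.1}$$

The family of measures $\nu^\zeta_\Lambda$ is covariant under Euclidean motions. Hence (3.1) holds for every congruent copy $R$ of $R_{n,h}$.

LEMMA 3.3. *For every $E$ of finite perimeter and every $\delta>0$, there is $\delta'>0$ such that*

$$\limsup_{L\to\infty}L^{1-d}\log\mathbb P_L(|E_L\triangle E|<\delta')\le-\tau\operatorname{Per}(E)+\delta.$$

PROOF. Fix $h$ and $\kappa>0$. By De Giorgi's blow-up theorem and the Vitali–Morse covering theorem, there are finitely many small disjoint cubes $W_j$, with sides $s_j$ and various orientations, such that $|\sum s_j^{d-1}-\operatorname{Per}(E)|\le\kappa$ and $E\cap W_j$ differs from the lower half of $W_j$ by volume at most $\kappa s_j^d$. Let $R_j$ be the copy of $R_{n_j,h}$ with the center and axes of $LW_j$, where $n_j=(1-2h)s_jL$. Then $\hat R_j\subset LW_j$. Take $\delta'=\kappa\min s_j^d$.

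Call a cell wrong if it lies in the upper half of $LW_j$ and in $LE_L$, or in the lower half and outside $LE_L$. If $|E_L\triangle E|<\delta'$, there are at most $C\kappa n_j^d$ wrong cells. Hence we can find two horizontal layers of $R_j$ of thickness 1, one in each half, that meet a set $S$ of at most $C\kappa n_j^{d-1}/h$ wrong cells. We take them at integer heights and at distance at least 2 from the top, middle and bottom planes. By Lemma 3.2(i), every crossing path has a point in $S$. Thus $\xi\setminus S\in\mathcal J(R_j)$.

For each fixed $S$, Lemma 2.1 gives

$$\nu^\zeta_{\hat R_j}(\xi\setminus S\in\mathcal J(R_j))\le e^{C\#S}\,\nu^\zeta_{\hat R_j}(\mathcal J(R_j)).$$

The two layers meet at most $Cn_j^{d-1}$ cells. So the sum of $e^{C\#S}$ over all possible layers and sets $S$ is at most $\exp(\epsilon_\kappa n_j^{d-1})$, where $\epsilon_\kappa\to0$ as $\kappa\to0$ for fixed $h$. By (3.1) and successive conditioning, the upper limit in the statement is at most $-(\tau_h-\epsilon_\kappa)(1-2h)^{d-1}\sum s_j^{d-1}$. Choose first $h$ and then $\kappa$ small. $\square$

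LEMMA 3.4. *Under* (1.3), $\liminf L^{1-d}\log\mathbb P_L(\#\omega=N)\ge-\tau I(v)$.

PROOF. *Step* 1. Choose a polyhedral set $F$ of volume $v$ with $\operatorname{Per}(F)\le I(v)+\delta$. By adding or removing a cube of side $o(1)$ away from $\partial F$, we obtain $F_L$ with $\int\rho_{F_L}=N/L^d$. Fix $h$. By (3.1), we can fix $n\ge1/h$ such that $\nu^\zeta_{\hat R}(\mathcal J(R))\ge e^{-(\tau+\delta)n^{d-1}}$ for all $\zeta$.

On each face of $L\partial F$ place copies of $R_{n,h}$, with their middle planes in the face, along a square grid of mesh $(1+2h)n$. Discard those within a suitable bounded distance of the boundary of the face, so that the sets $\hat R$ do not overlap. Let $S$ consist of the cells within distance 1 of the lateral sides of these boxes or of the uncovered part of $L\partial F_L$. Then $\#S\le Ch\operatorname{Per}(F)L^{d-1}$ for large $L$.

Let $\mathcal S$ be the event that $S$ is empty and all the events $\mathcal J(R)$ occur. Since these events are decreasing, Lemma 2.1 and successive conditioning give

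$$\mathbb P_L(\mathcal S)\ge\exp\{-(\tau+\delta+Ch)\operatorname{Per}(F)L^{d-1}\}. \tag{3.2}$$

On $\mathcal S$, no path joins points outside the boxes that lie on opposite sides of $L\partial F_L$. Such a path would have to cross a box from bottom to top.

*Step* 2. Split $F_L$ and its complement into a bounded number of convex polytopes $P_j$ of diameter at most $1/10$. Let $r=\log^2L$, and let $Q_j$ be the set of points of $LP_j$ at distance at least $4r$ from its boundary. Assign to $Q_j$ the sign $+$ if $P_j\subset F_L$, and the sign $-$ otherwise.

The event $\mathcal S$ does not depend on the points in $Q_j^{3r}$. By Lemma 2.3(i) and (2.2), the following holds for all $j$ with probability tending to 1, given $\mathcal S$. There is at most one long cluster, and the coloring $\sigma_\pm$ with the assigned sign has $\rho_\pm|Q_j|+o(L^{d-3/4})$ points of color $+$.

By Step 1, the clusters containing these long clusters can all receive the assigned signs. They do so with conditional probability bounded below, independently of the colors of the other clusters. By (a), the number of points outside the $Q_j$ is $O(rL^{d-1})$ except on a negligible event. Therefore

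$$\mathbb P_L(|\#\omega-N|\le L^{d-3/4})\ge c_F\,\mathbb P_L(\mathcal S),\qquad c_F>0. \tag{3.3}$$

*Step* 3. Given $\omega_-$, the number $\#\omega$ is Poisson with some mean $t\le\beta L^d$. If $|t-N|>L^{d-3/8}$, the event in (3.3) has conditional probability at most $2\exp(-cL^{d-3/4})$. Otherwise, the Poisson weights of the integers within $L^{d-3/4}$ of $N$ agree up to a factor $\exp(CL^{d-9/8})$. Hence $\mathbb P_L(\#\omega=N)\ge e^{-o(L^{d-1})}\mathbb P_L(\mathcal S)$. Let $h$ and $\delta$ tend to 0 in (3.2). $\square$

PROOF OF THEOREM 3.1. On $\{\#\omega=N,\ \operatorname{Per}(E_L)\le K\}$, Lemma 3.2(iii) shows that $|E_L|$ is arbitrarily close to $v$, outside a negligible event. In particular $\operatorname{Per}(E_L)\ge I(v)/2$ there. Lemmas 3.2(ii) and 3.4 then give $\tau\ge1/2$.

Fix $K>\tau I(v)$. By the same two lemmas, we may discard the event $\operatorname{Per}(E_L)>K$. The family

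$$\mathcal K_\delta=\{E:\ \operatorname{Per}(E)\le K,\ |E|=v,\ \operatorname{dist}_{L^1}(\rho_E,\mathcal M)\ge\delta\}$$

is compact. If $\delta>0$, lower semicontinuity gives $\operatorname{Per}\ge I(v)+c_\delta$ on it, with $c_\delta>0$. Cover it by finitely many neighborhoods from Lemma 3.3. By compactness, they also cover the family obtained by relaxing $|E|=v$ slightly. Dividing the resulting bound by that of Lemma 3.4, and using Lemma 3.2(iii), proves the first assertion. The same covering of $\mathcal K_0$ gives the upper bound in the second. $\square$

COROLLARY 3.5. *Let $\mathcal A_L$ depend on $\omega\cap[-6\ell,6\ell]^d$. If $\mathbb P_\pm(\mathcal A_L)\to0$ for both signs, then $\mu_N(\mathcal A_L)\to0$.*

PROOF. Combine Lemmas 2.4 and 3.4 with the translation invariance of $\mu_N$. $\square$

**4. Motion of the droplet.**

4.1. *The effective mass.* For $\rho\in\mathcal M$, define the symmetric matrix $M=M(\rho)$ by

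$$e\cdot Me=\bar\rho|e|^2-\min_{\psi\in H^1(\mathbb T)}\int_{\mathbb T}\rho\,|e-\nabla\psi|^2dy,\qquad e\in\mathbb R^d. \tag{4.1}$$

The minimizer $\psi_e$ of mean zero satisfies

$$\operatorname{div}\{\rho(e-\nabla\psi_e)\}=0,\qquad Me=\int\rho\nabla\psi_e,\qquad e\cdot Me=\int\rho|\nabla\psi_e|^2. \tag{4.2}$$

Thus $M\ge0$, and $Me=0$ exactly when $\rho$ is constant in the direction $e$. We write $M^{-1}$ for the inverse on $(\ker M)^\perp$, extended by zero.

ASSUMPTION I. Up to translations, $\mathcal M$ has finitely many elements.

This is a condition on $d$ and $v$ alone. It holds in every dimension when $v$ is close to 0 or 1, where the minimizers are balls or their complements [17]. It holds for all $v$ when $d=2$, where the minimizers are disks, strips and complements of disks [13]. According to the recent preprint [18], it holds for all $v$ when $d=3$ as well.

4.2. *Identification of the limit.* Let $\mathfrak M$ be the compact space of measures on $\mathbb T$ with mass at most $\rho_+$, with the weak topology.

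THEOREM 4.1. *Let $d\ge2$, fix $\beta\ge\beta_0(d)$, assume* (1.3), *and let $\mathbf x(0)$ have law $\mu_N$. Then $\{\pi^L\}$ is tight in $C([0,T],\mathfrak M)$ for every $T$, and all limit paths stay in $\mathcal M$. Under Assumption I, every limit has the law of*

$$\pi_t(dy)=\rho(y-\eta(t))\,dy.$$

*Here $\rho$ is a random element of $\mathcal M$ whose law is invariant under the isometries of $\mathbb T$. Given $\rho$, the process $\eta$ is a Brownian motion from $0$ with covariance $tM(\rho)^{-1}$.*

If the minimizer is unique up to isometries, the limit is unique. For a ball, $M$ is scalar by cubic symmetry. This gives the following.

COROLLARY 4.2. *There is $v_0(d)>0$ such that, for $0<v\le v_0(d)$, the process $\pi^L$ converges in law to $\rho_B(y-\eta_0-w(t)/\sqrt m)\,dy$. Here $B$ is a ball of volume $v$, the point $\eta_0$ is uniform on $\mathbb T$, $w$ is an independent standard Brownian motion, and $m>0$ is given by* (1.4).

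A *cylinder function* is a smooth function of finitely many Fourier coefficients of $\pi$. A *cylinder field* $V(\pi,y)\in\mathbb R^d$ depends smoothly on $y\in\mathbb T$ in addition. The next proposition says that moving all particles with a velocity $V$ almost preserves $\mu_N$, in the norm dual to the Dirichlet form, whenever $\rho V$ is divergence free. The flow may cross the interface. The proof is in Section 5.

PROPOSITION 4.3. *Let $V,J$ be cylinder fields with $\operatorname{div}_yJ=0$. Let $f=f_L\in H^1(\mathbb T_L^N)$ be symmetric, with $\|f\|_\infty\le L^{d+2}$ and*

$$\limsup_{L\to\infty}L^{-d}\mu_N\Big[\sum_i|\nabla_{x_i}f|^2\Big]\le b^2.$$

*Then, with $C$ depending only on $d$ and $\beta$,*

$$\limsup_{L\to\infty}\Big|L^{-d}\mu_N\Big[\sum_iV(\pi,x_i/L)\cdot\nabla_{x_i}f\Big]\Big|\le Cb\sup_{\rho\in\mathcal M}\|\rho V(\rho,\cdot)-J(\rho,\cdot)\|_{L^2(\mathbb T)}.$$

PROOF OF THEOREM 4.1. *Step* 1. Let $\phi$ be smooth. By reversibility [16], an increment of $\langle\pi^L_t,\phi\rangle$ is half the difference of a forward and a backward martingale increment. Both martingales have quadratic variation growing at the rate $\langle\pi,|\nabla\phi|^2\rangle\le C_\phi$. Hence $E\langle\pi^L_t-\pi^L_s,\phi\rangle^4\le C_\phi|t-s|^2$, which gives tightness. By Theorem 3.1, a limit path lies in $\mathcal M$ at rational times, and so at all times.

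*Step* 2. Under Assumption I, finitely many Fourier coefficients separate the points of $\mathcal M$. Indeed, different translation classes are separated by compactness. Within a class, the stabilizers of the truncated Fourier series form a decreasing sequence of closed subgroups of $\mathbb T$, which is eventually constant.

These coefficients embed $\mathcal M$ in a Euclidean space as a finite union of orbits of $\mathbb T$, hence as a compact manifold. Let $\mathfrak r$ be the nearest point projection onto it. Let $\vartheta$ be a cylinder function equal to 1 near $\mathcal M$ and supported where $\mathfrak r$ is smooth.

For a cylinder function $G$, let $G'(\pi,y)$ be its functional derivative and let $\partial G(\pi)=\langle\pi,\nabla G'(\pi,\cdot)\rangle$ be its gradient under translations of $\pi$. Then

$$\nabla_{x_i}G(\pi)=L^{-d-1}\nabla G'(\pi,x_i/L),\qquad L\sum_i\nabla_{x_i}G=\partial G.$$

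Fix $G$ and set

$$e(\pi)=\vartheta(\pi)\,(M^{-1}\partial G)(\mathfrak r\pi),\qquad\mathcal GG=\tfrac12\,\partial\cdot e.$$

On $\mathcal M$ we have $\mathcal GG=\frac12\partial\cdot M^{-1}\partial G$, which is the generator of the claimed limit.

*Step* 3. We modify $G$ off $\mathcal M$. Define $M_k$ and $\psi^k_e$ by restricting (4.1) to trigonometric polynomials of degree at most $k$. Then $M_ke=\int\rho\nabla\psi^k_e$, $\psi^k_e\to\psi_e$ in $H^1$, and $M_k\uparrow M$. In particular $\ker M_k=\ker M$ for large $k$.

For $\rho\in\mathcal M$, let $\Psi_\rho=\psi^k_{e'}$ with $e'=M_k^{-1}\partial G(\rho)$. Since $\partial G(\rho)\perp\ker M$,

$$\int\rho\nabla\Psi_\rho=\partial G(\rho). \tag{4.3}$$

Define the cylinder function

$$F(\pi)=\vartheta(\pi)\{G(\mathfrak r\pi)+\langle\pi-\mathfrak r\pi,\Psi_{\mathfrak r\pi}\rangle\}.$$

On $\mathcal M$ we have $F=G$ and $F'(\rho,\cdot)=\Psi_\rho$. Indeed, a variation of $\mathfrak r\pi$ is an infinitesimal translation, and the two terms it produces cancel by (4.3).

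Put $V=e-\nabla F'$. Let $J(\pi,\cdot)$ be $\vartheta(\pi)$ times a mollification, at scale $1/k$, of $\rho(e(\rho)-\nabla\psi_{e(\rho)})$ with $\rho=\mathfrak r\pi$. By (4.2), $\operatorname{div}_yJ=0$. Moreover,

$$\delta_k:=\sup_{\rho\in\mathcal M}\|\rho V(\rho,\cdot)-J(\rho,\cdot)\|_2\longrightarrow0\qquad(k\to\infty).$$

*Step* 4. Let $\mathcal L$ be the generator of $\mathbf x(L^{d+2}t)$. Its Dirichlet form is

$$\mathcal D(f,h)=\tfrac12L^{d+2}\mu_N\Big[\sum_i\nabla_{x_i}f\cdot\nabla_{x_i}h\Big].$$

Let $u$ solve $u-\mathcal Lu=G-\mathcal GG$. It is symmetric, and $\|u\|_\infty$ and $\mathcal D(u,u)$ are bounded uniformly in $L$. Put $h=u-F$. By Theorem 3.1, $\limsup_L\mathcal D(F,F)$ is bounded uniformly in $k$, and hence so is $\limsup_L\mathcal D(h,h)$.

Translation invariance of $\mu_N$ gives $\frac12L\mu_N[e\cdot\sum_i\nabla_{x_i}h]=-\mu_N[h\,\mathcal GG]$. Testing the equation for $u$ against $h$, and using $\nabla F'=e-V$, we obtain

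$$\mu_N[h^2]+\mathcal D(h,h)=\mu_N[(G-F)h]+\tfrac12L\,\mu_N\Big[\sum_iV(\pi,x_i/L)\cdot\nabla_{x_i}h\Big].$$

By Theorem 3.1, $G-F\to0$ in $L^2(\mu_N)$. Proposition 4.3 with $f=L^{d+1}h$ bounds the upper limit of the last term by $C_G\delta_k$. Since $u$ does not depend on $k$, it follows that $u-G\to0$ in $L^2(\mu_N)$. Consequently $\mathcal Lu-\mathcal GG\to0$ as well.

Along the time-changed process, $u-\int_0^t\mathcal Lu\,ds$ is a martingale. By stationarity, $G(\pi_t)-\int_0^t\mathcal GG(\pi_s)\,ds$ is therefore a martingale under every limit law. Each translation class in $\mathcal M$ is a torus, and every smooth function on it is the restriction of a cylinder function. This martingale problem has constant coefficients and characterizes the stated Brownian motion. The invariance of the law of $\rho$ is inherited from $\mu_N$. $\square$

**5. Proof of Proposition 4.3.** In this section $\Lambda=\Lambda_\ell$, and $\mathbb P,\mathbb E$ refer to either of $\mathbb P_\pm$. Set

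$$\lambda(x,\omega)=\beta\exp\{-\beta|B(x,1)\setminus\omega^1|\}\in[c,\beta].$$

The Gibbs property of $\omega$ gives the Georgii–Nguyen–Zessin identity

$$\mathbb E\sum_{x\in\omega}\Phi(x,\omega\setminus x)=\int\mathbb E[\lambda(x,\omega)\Phi(x,\omega)]\,dx. \tag{5.1}$$

In particular $\mathbb E_\pm\lambda=\rho_\pm$.

Given the other particles, one particle has density proportional to $\lambda$. Moving it with velocity $J/\lambda$, where $\operatorname{div}J=0$, therefore preserves $\mu_N$ exactly, even at the interface. We shall show that inside either phase this motion can replace the collective motion with velocity $J/\rho_\pm$.

5.1. *Reduction to a pure phase.* Fix a smooth probability density $\chi$ supported in $(-1,1)^d$, and let $\chi_\ell=\chi*\chi(\cdot/\ell)$. For a number $\rho$, put

$$\mathcal W_\rho f=\ell^{-d}\sum_{x\in\omega}\chi_\ell(x)\Big(1-\frac\rho{\lambda(x,\omega\setminus x)}\Big)\nabla_xf,\qquad\Gamma f=\ell^{-d}\sum_{x\in\omega\cap\Lambda}|\nabla_xf|^2.$$

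Let $\alpha$ denote the pair formed by $\#(\omega\cap\Lambda)$ and $\omega\cap(\Lambda^2\setminus\Lambda)$. A function $f$ of $\omega\cap\Lambda^2$ is *admissible* if, for fixed $\alpha$, it is an $H^1$ function of the positions in $\Lambda$, and $\mathbb E[f^2+\Gamma f]<\infty$.

LEMMA 5.1. *For large $L$ and all bounded admissible $f$,*

$$|\mathbb E_\pm\mathcal W_{\rho_\pm}f|\le\ell^{-1/5}(\mathbb E_\pm\Gamma f)^{1/2}+L^{-d-3}\|f\|_\infty.$$

PROOF OF PROPOSITION 4.3. *Step* 1. Condition on the points outside $\Lambda$ and on the number inside. The law in $\Lambda$ is then the same canonical Gibbs measure $\mu^\alpha$ under $\mathbb P_+$, $\mathbb P_-$ and $\mu_N$. Let $\hat\rho=\hat\rho(\alpha)$ be the one of $\rho_\pm$ nearer to $\varrho(0)$, and write $\mathcal W=\mathcal W_{\hat\rho}$. For a coordinate vector $e$, define

$$\kappa(\alpha)=\sup\{\mu^\alpha[e\cdot\mathcal Wg]-\ell^{-1/5}\mu^\alpha[\Gamma g]\}\ge0,$$

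where $g$ runs over the symmetric $H^1$ functions bounded by $L^{d+2}$.

A countable family suffices in this supremum, so near maximizers with nonnegative value can be chosen measurably in $\alpha$. Combine them into one function, set equal to zero where $\hat\rho\ne\rho_\pm$. It is admissible, because $|\mathcal Wg|\le C(\varrho(0)\Gamma g)^{1/2}$. Lemma 5.1 gives

$$\mathbb E_\pm[\kappa;\ \hat\rho=\rho_\pm]\le\ell^{-1/5}+L^{-1}.$$

By (2.2), $\kappa\to0$ in $\mathbb P_\pm$-probability. By Corollary 3.5, the same holds under $\mu_N$.

Let $\mathcal F$ be generated by $\omega\setminus\Lambda$. For every $\delta>0$,

$$\mu_N\big|\mu_N[e\cdot\mathcal Wf\mid\mathcal F]\big|\le\delta+\ell^{-1/5}\mu_N[\Gamma f]+C\mu_N[\varrho(0);\kappa>\delta]^{1/2}\mu_N[\Gamma f]^{1/2}.$$

Theorem 3.1 and translation invariance give $\mu_N|\varrho(0)-\hat\rho|\to0$, so $\mu_N[\varrho(0);\kappa>\delta]\to0$. Apply the inequality in every translate $y+\Lambda$, indicated by a subscript $y$, and average. This yields

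$$L^{-d}\int_{\mathbb T_L}\mu_N\big|\mu_N[\mathcal W_yf\mid\mathcal F_y]\big|\,dy\longrightarrow0. \tag{5.2}$$

*Step* 2. Moving all particles of $y+\Lambda$ to $y$ changes $V(\pi,y/L)$ by $O(\ell/L)$ and makes it $\mathcal F_y$-measurable. Hence (5.2) implies

$$L^{-d}\int_{\mathbb T_L}\mu_N[V(\pi,y/L)\cdot\mathcal W_yf]\,dy\longrightarrow0. \tag{5.3}$$

Write $\lambda_i=\lambda(x_i,\omega\setminus x_i)$, and let $\pi^{(i)}$ be $\pi$ without the $i$th particle. Integration in $x_i$ gives

$$\mu_N[\lambda_i^{-1}J(\pi^{(i)},x_i/L)\cdot\nabla_{x_i}f]=0. \tag{5.4}$$

By (5.3), (5.4) and the smoothness of $V$ and $J$, the quantity to be estimated equals, up to $o(1)$,

$$L^{-d}\mu_N\Big[\sum_i\frac{\nabla_{x_i}f}{\lambda_i}\cdot\int\ell^{-d}\chi_\ell(x_i-y)\,(\hat\rho_yV-J)(\pi,y/L)\,dy\Big].$$

By the Cauchy–Schwarz and Jensen inequalities, its modulus is at most

$$C(b+o(1))\,\mu_N\Big[\int_{\mathbb T}\varrho(y)\,|\hat\rho_{Ly}V(\pi,y)-J(\pi,y)|^2dy\Big]^{1/2}.$$

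If $\varrho$ is close in $L^1$ to $\rho\in\mathcal M$, then $\hat\rho_{Ly}=\rho(y)$ outside a set of small measure, and the fields at $\pi$ are uniformly close to those at $\rho$. Theorem 3.1 completes the proof. $\square$

5.2. *Proof of Lemma 5.1.* Put $A=24d^2$, $s=\log^2\ell$ and $\Lambda'=3\ell e_1+[0,\ell]^d$. The following lemma, proved in Section 5.3, expresses a difference of local observables through jumps of single particles.

LEMMA 5.2. *Let $g$ be a function of $\omega\cap[-5,5]^d$, bounded by $C$ times the square of the number of these points, and write $g_z=g\circ\theta_z$. Let $L$ be large. For $z\in[-\ell,\ell]^d$ and $z'\in\Lambda'$ there is a function $K(u,\omega)$ with the following properties.*

(i) *It vanishes for $|u|>s$, depends only on $\omega\cap\{z,z'\}^s$, and satisfies $|K|\le\exp(Cs^d)$.*

(ii) $\int\mathbb E K(u,\omega)^2du\le\ell^{1/2}$.

(iii) *For $f=f(\omega)\in L^2(\mathbb P)$, set $\delta_uf(\omega)=f(\omega\cup\{z+u\})-f(\omega\cup\{z'+u\})$. Then*

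$$\Big|\mathbb E[f(g_z-g_{z'})]-\int\mathbb E[K(u,\omega)\,\delta_uf(\omega)]\,du\Big|\le\ell^{-A/4}\|f\|_2.$$

PROOF OF LEMMA 5.1. *Step* 1. Write $\rho=\rho_\pm$. Let $\bar f(x)=\mathbb Ef(\omega\cup x)$ and $f_0=\sum_{x\in\omega\cap\Lambda}\bar f(x)$. By (5.1), Jensen's inequality and (a),

$$\mathbb E\mathcal W_\rho f_0=0,\qquad\mathbb E\Gamma f_0\le C\,\mathbb E\Gamma f,\qquad\|f_0\|_2\le C\ell^d\|f\|_\infty.$$

Note also that $\ell^{d-1-A/4}=o(L^{-d-3})$. Replacing $f$ by $f-f_0$, it is therefore enough to prove

$$|\mathbb E\mathcal W_\rho f|\le C\ell^{-2/9}(\mathbb E\Gamma f)^{1/2}+C\ell^{-1-A/4}\|f\|_2 \tag{5.5}$$

for admissible $f$ such that $\phi(x,\omega):=f(\omega\cup x)$ has expectation independent of $x\in\Lambda$.

*Step* 2. Integration by parts gives

$$\mathbb E\mathcal W_\rho f=-\ell^{-d}\,\mathbb E\Big[f\sum_{x\in\omega}\Big\{\Big(1-\frac\rho{\lambda(x,\omega\setminus x)}\Big)\nabla\chi_\ell(x)-\beta\chi_\ell(x)\nabla_xH\Big\}\Big].$$

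The gradient $\nabla_xH$ is the integral of the outer normal over the uncovered part of $\partial B(x,1)$. Apply the divergence theorem to the intersection of this ball with the Voronoi cell of $x$. As in [6], this gives

$$\nabla_xH=\sum_{y\in\omega\setminus x}A_{xy}\frac{x-y}{|x-y|},$$

where $A_{xy}$ is the area of the part of the common Voronoi face inside $B(x,1)$. This area is symmetric in $x,y$, is bounded, vanishes for $|x-y|>2$, and depends only on $\omega\cap B(x,2)$. Thus

$$\sum_x\chi_\ell(x)\nabla_xH=\frac12\sum_{x\ne y}A_{xy}\frac{x-y}{|x-y|}\int_0^1(x-y)\cdot\nabla\chi_\ell(y+t(x-y))\,dt.$$

Now insert $\nabla\chi_\ell(x)=\ell^{-1}\int\nabla\chi(z/\ell)\chi(x-z)\,dz$. Each component of $\mathbb E\mathcal W_\rho f$ becomes a sum of $d$ terms of the form $\ell^{-d-1}\int\partial_j\chi(z/\ell)\,\mathbb E[fg_z]\,dz$, with $g$ as in Lemma 5.2. Since $\int\partial_j\chi=0$, such a term equals

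$$\ell^{-2d-1}\int dz\int_{\Lambda'}dz'\,\partial_j\chi(z/\ell)\,\mathbb E[f(g_z-g_{z'})].$$

By Lemma 5.2(iii), this is $\ell^{-1}\mathbb E\int_\Lambda\phi Y\,dx$, up to the last term in (5.5). Here

$$Y=\ell^{-2d}\iint\partial_j\chi(z/\ell)\,Y_{z,z'}\,dz\,dz',\qquad Y_{z,z'}(x)=K(x-z,\omega)-K(x-z',\omega),$$

and $K$ is the kernel belonging to $(z,z')$.

*Step* 3. Each $Y_{z,z'}$ has integral zero. Since $\mathbb E\phi$ is constant, we may replace $Y$ by $Y-\mathbb EY$. Let $\|\cdot\|_{-1}$ be the Hilbert norm dual to $\|\nabla\phi\|_{L^2(\Lambda)}$. With $q=2d/(d-1)$, the Sobolev–Poincaré inequality reads $\inf_c\|\phi-c\|_q\le C\ell^{1/2}\|\nabla\phi\|_2$. By Hölder's inequality and Lemma 5.2(i), (ii),

$$\mathbb E\|Y_{z,z'}\|_{-1}^2\le Cs\,\ell^{3/2}.$$

Let $r=s^{d+1}$. If both $|z_1-z_2|$ and $|z_1'-z_2'|$ exceed $6r$, then Lemmas 2.3(ii) and 5.2(i) show that the covariance of $Y_{z_1,z_1'}$ and $Y_{z_2,z_2'}$ is smaller than any power of $1/\ell$. The other quadruples form a fraction at most $C(r/\ell)^d$ of all. Hence

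$$\mathbb E\|Y-\mathbb EY\|^2_{-1}\le Cs\,r^d\,\ell^{3/2-d}.$$

By (5.1), $\mathbb E\|\nabla\phi\|_2^2\le C\ell^d\,\mathbb E\Gamma f$. Our term is therefore at most $C(sr^d)^{1/2}\ell^{-1/4}(\mathbb E\Gamma f)^{1/2}$, which proves (5.5). $\square$

5.3. *Proof of Lemma 5.2.* Let $\xi$ and $\xi'$ now denote the colored configuration seen from $z$ and from $z'$. Call a cell in $B(0,s)$ *bad* if it is empty in $\xi$ or in $\xi'$. Any $m$ given cells are bad with probability at most $(2p)^m$. Put

$$n=\Big\lceil\frac{A\log\ell}{\beta a^d}\Big\rceil,\qquad Q=[-5,n]\times[-5,5]^{d-1}.$$

Then $p^n\le C_d^n\ell^{-A}$. Once $a$ is fixed, we take $\beta_0$ so large that

$$C_a^{\,n}\le\ell^{1/8}\qquad\text{for large }\ell, \tag{5.6}$$

for each of the finitely many constants $C_a$ below.

Let $\mathcal C$ be the family of bad cells chained to $Q$, and let $D$ be the hull. For $j\in\mathbb Z$, let $D_j=D\cap\{|u_1-j|\le2\}$, and let $\mathcal C_j$ be the family of bad cells chained to $D_j$. Let $G$ be the event that:

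1. $\#\mathcal C\le n$, and $\#\mathcal C_j\le n$ for all $j$;
2. the collar of $D$ has the same color in $\xi$ and in $\xi'$;
3. $\omega$ has at most $s^d$ points in $(z+D)\cup(z'+D)$.

Condition 2 makes sense because the points of the collar belong to a single cluster in each configuration. Let $G_D$ be the part of $G$ on which the hull is $D$. It depends only on the points within distance $C_dn\le s/2$ of $z$ and $z'$.

Let $\Theta_{D,t}$ be the map that exchanges $z+u$ and $z'+u$ for all $u\in D$ with $u_1<t$. Write $\Theta_D=\Theta_{D,\infty}$, and let

$$\Delta_{D,t}(\omega)=H(\Theta_{D,t}\omega)-H(\omega)$$

be the resulting finite change of energy. In the next lemma it is essential that the constant be close to 1.

LEMMA 5.3. *On $G_D$, for $|t-j|\le1/2$,*

$$\Delta_{D,t}\le(1+C_d\bar a)\,a^d\,\#\mathcal C_j.$$

PROOF. Let $W$ be the set of $y$ such that $B(y,1)$ contains a $+$ point in exactly one of $\xi,\xi'$. Let $T=D\cap\{u_1<t\}$. Consider how many of the two points $z+y$, $z'+y$ lie in $\omega^1$. The exchange increases this number only if $y\in W$ and $B(y,1)$ meets both $T$ and its complement, and then by at most one.

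If $y\in(\partial D)^1$, the ball $B(y,1)$ lies in the collar, so $y\notin W$ by condition 2. Therefore

$$\Delta_{D,t}\le|W\cap D\cap\{|y_1-t|\le1\}|. \tag{5.7}$$

Let $\Sigma$ be the family of cells of $D$ meeting this slab. They lie in $D_j$. Call the color opposite to that of the collar the minority color. We estimate (5.7) in each column of cells parallel to $e_1$.

*Case* 1: *a cell of $\Sigma$ in the column contains a minority point $x$, in $\xi$ or in $\xi'$.* The cluster $Z$ of $x$ cannot enter the collar, so $Z^{1/2}\subset D$. The connected set $\gamma(Z)$ meets every ray from $x$. The ray in direction $e_2$ shows that it meets $D_j$. By (2.1), all cells at distance less than $1/2-\bar a$ from $\gamma(Z)$ are bad, and so they belong to $\mathcal C_j$.

The rays in directions $\pm e_1$ meet $\gamma(Z)$ at two points, each at distance at least $1/2$ from $x$. Thus the cells of $\mathcal C_j$ in the column cover two disjoint segments of length $1-2\bar a$, and their volume is at least $(2-4\bar a)a^{d-1}$. The column contributes at most $2a^{d-1}$ to (5.7), which is at most $1+3\bar a$ times that volume.

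*Case* 2: *the column has no such point.* Its bad cells in $\Sigma$ belong to $\mathcal C_j$ and contribute at most their volume. Each of its other cells in $\Sigma$ contains a point of the color of the collar in both configurations. If this color is $+$, the cell misses $W$. If it is $-$, the part of $W$ in the cell lies in the layer

$$W'=\{y\in D_j:\ 1-\bar a<\operatorname{dist}(y,\theta_z\omega)\le1\}$$

or in the corresponding layer for $z'$.

It remains to bound $|W'|$. Let $x(y)$ be the point of $\theta_z\omega$ nearest to $y$. For $\sigma\in[1/3,2/3]$, the map $y\mapsto x(y)+\sigma(y-x(y))$ sends each Voronoi cell into itself. It multiplies volumes by $\sigma^d$ and the distance from $\theta_z\omega$ by $\sigma$. Hence the images of $W'$ are disjoint for values of $\sigma$ spaced by $\bar a$, and there are at least $1/(3\bar a)$ such values.

A cell meeting one of these images has all its points at distance in $(0,1]$ from $\theta_z\omega$, so it is empty in $\xi$. It is also within distance 1 of $D_j$, so it belongs to $\mathcal C_j$. This gives $|W'|\le3^{d+1}\bar a\,a^d\#\mathcal C_j$. Adding the contributions proves the lemma. $\square$

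We now fix $a$ so that $C_d\bar aA\le1/8$, with the constant of Lemma 5.3.

PROOF OF LEMMA 5.2. *Step* 1. We estimate $\mathbb P(G^c)$. If a set meets at most $C_an$ cells, there are at most $C_a^n$ families of at most $n$ cells that are chained to it. This applies to $Q$. It also applies to $D_j$ when $\#\mathcal C\le n$, because every line parallel to $e_1$ that meets $D$ meets $\partial D\subset(Q\cup\mathcal C)^5$. At most $C_dn$ of the sets $D_j$ are then nonempty. Hence condition 1 fails with probability at most $C_a^n(2p)^n$, and at most $C_a^n$ hulls occur on $G$.

Suppose that condition 1 holds and condition 2 fails. Then one of the two collars belongs to a cluster $Z$ whose color is opposite to the phase. By Lemma 2.3(iii), $Z$ is finite. So $\gamma(Z)$ yields a connected family of at least $n$ empty cells surrounding the origin, which has probability at most $C_d^np^n$.

Under condition 1, the set $D$ lies in a fixed ball of volume $o(s^d)$. By (a), condition 3 then fails with probability at most $e^{-s^d}$. Altogether, (5.6) gives $\mathbb P(G^c)\le\ell^{1-A}$. Since $g\in L^6$, Hölder's inequality yields

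$$|\mathbb E[f(g_z-g_{z'});G^c]|\le\ell^{-A/4}\|f\|_2. \tag{5.8}$$

*Step* 2. Apply $\Theta_D$ to both colors. It leaves the bad cells unchanged. By condition 2, it creates no pair of opposite colors within distance 1. It therefore maps $G_D$ onto itself and, by the Gibbs property, preserves $\mathbb P$ there. Since it exchanges $g_z$ and $g_{z'}$,

$$\mathbb E[f(g_z-g_{z'});G_D]=\mathbb E[(f-f\circ\Theta_D)\,w_D],\qquad w_D(\omega)=g_z(\omega)\,\mathbb P(G_D\mid\omega).$$

By (a), $w_D$ is a local function of $\omega$. By condition 3, $|w_D|\le Cs^{2d}$.

As $t$ increases, $\Theta_{D,t}\omega$ passes from $\omega$ to $\Theta_D\omega$ by jumps of single particles between $z+u$ and $z'+u$. Write $f-f\circ\Theta_D$ as the corresponding telescoping sum and apply (5.1). The last expectation becomes

$$\int_D\mathbb E[b_D(u,\omega)\,\delta_uf(\Theta_{D,u_1}\omega)]\,du,$$

where

$$b_D(u,\omega)=\lambda(z+u,\omega)\,w_D(\omega\cup\{z+u\})-\lambda(z'+u,\omega)\,w_D(\omega\cup\{z'+u\}).$$

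The involution $\Theta_{D,t}$ preserves Lebesgue measure, so the Gibbs property of $\omega$ gives

$$\mathbb E[\Phi\circ\Theta_{D,t}]=\mathbb E[\Phi\,e^{-\beta\Delta_{D,t}}]. \tag{5.9}$$

Together with (5.8), this proves (iii) for

$$K=\sum_DK_D,\qquad K_D(u,\omega)=1_D(u)\,b_D(u,\Theta_{D,u_1}\omega)\,e^{-\beta\Delta_{D,u_1}(\omega)}.$$

Property (i) is clear from this formula.

*Step* 3. By (5.9), $\mathbb EK_D^2=\mathbb E[b_D^2e^{\beta\Delta_{D,u_1}}]$ for $u\in D$. Adding one particle changes $\Delta_{D,t}$ by at most $|B(0,1)|$. Using (5.1) once more, together with condition 3 and $\mathbb P(G_D\mid\omega)^2\le\mathbb P(G_D\mid\omega)$, we get

$$\int\mathbb EK_D^2\,du\le Cs^{5d}\,\mathbb E\Big[\sup_te^{\beta\Delta_{D,t}};\ G_D\Big].$$

Apply Lemma 5.3, and sum over $j$ and over the at most $C_a^n$ possible families $\mathcal C_j$. A family of $m\le n$ cells contributes at most

$$(2p)^m\,e^{\beta(1+C_d\bar a)a^dm}\le C_d^{\,n}\,e^{C_d\bar a\beta a^dn}\le C\,C_d^{\,n}\,\ell^{1/8}.$$

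Here the factor $e^{-\beta a^d}$ in $p$ has canceled the main part of the energy barrier. Summing the $L^2$ norms over $D$ and using (5.6), we obtain

$$\int\mathbb EK^2du\le Cs^{5d}\,C_a^{\,n}\,\ell^{1/8}\le\ell^{1/2}.$$

This is (ii). $\square$

**6. Concluding remarks.**

6.1. For a ball, take $\psi(y)=y_1$ on the ball in (1.4). This shows that $0<\bar\rho-m\le C_v\rho_-$, with $C_v$ independent of $\beta$. By Lemma 2.3(iv), $m/\bar\rho\to1$ as $\beta\to\infty$ at fixed $v$, in agreement with the translational motion found in [9]. For a slab, the effective mass in the normal direction is the difference between the arithmetic and harmonic means of the density:

$$m=\bar\rho-\Big(\frac v{\rho_+}+\frac{1-v}{\rho_-}\Big)^{-1}.$$

6.2. The proof of Theorem 4.1 also applies to initial laws with uniformly bounded densities with respect to $\mu_N$, because all error terms vanish in $L^2(\mu_N)$. The law of $\rho$ is then the limit of the law of $\pi^L_0$. Initial states far from equilibrium are not covered.

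6.3. Low temperature enters through the Peierls estimates and through (5.6). We do not know whether the results hold up to the critical temperature. For a crystalline phase, we expect Lemma 5.1 to fail, since a collective motion displaces the lattice while the motion of a single particle does not. The rotational motion of [9] at fixed temperature would therefore need a different argument.
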